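# The Mackey formula at positive depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a Lusztig induction functor for every connected affine algebraic group over a finite field, and prove that it satisfies the Mackey formula for all pairs of Levi subgroups and all representations. For Moy–Prasad quotients of parahoric subgroups it agrees with parahoric Lusztig induction on generic representations, and on all representations when the Levi subgroup is elliptic and the parabolic is convex. There is no restriction on the depth or the residue field. We also prove the Mackey formula for the Harish-Chandra functors of Crisp, Meir and Onn.

## 1. Introduction

Let $k$ be a non-archimedean local field with residue field $\mathbb F_q$ of characteristic $p$, and let $\breve k$ be its completed maximal unramified extension. Let $\mathbf G$ be a connected reductive $k$-group split over $\breve k$, and $\mathbf x$ a point of its building. The Moy–Prasad quotient $G_r=\mathbf G(\breve k)_{\mathbf x,0}/\mathbf G(\breve k)_{\mathbf x,r+}$ is the perfection of a connected affine algebraic group over $\mathbb F_q$, with Frobenius $F$. Perfection changes neither points nor cohomology, and we ignore it.

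A *twisted Levi subgroup* is a $k$-rational Levi factor $\mathbf L$ of a $\breve k$-parabolic $\mathbf P=\mathbf L\mathbf V$. We assume that it contains a $\breve k$-split maximal $k$-torus whose apartment contains $\mathbf x$. Write $L,P,V$ for the corresponding subgroups of $G_r$. The alternating sum of the compactly supported cohomology of $\{x\in G_r:x^{-1}F(x)\in F(V)\}$ defines *parahoric Lusztig induction* $R_{L,P}$.

The basic problem about these functors is to compute their scalar products. The expected answer is the Mackey formula for $H=G_r$:

$$
{}^*R^H_L\circ R^H_M=\sum_{x\in L^F\backslash \mathcal S^F/M^F}R^L_{L\cap{}^xM}\circ{}^*R^{{}^xM}_{L\cap{}^xM}\circ\operatorname{ad}x. \tag{M}
$$

Here ${}^*R$ is the adjoint of $R$, and $\mathcal S$ is the set of $x$ such that $L\cap{}^xM$ contains a maximal torus of $H$. For $r>0$ the formula can fail for $R_{L,P}$. For $\mathrm{GL}_2(\mathcal O_k/\mathfrak p^{r+1})$, the permutation representation on the projective line has $r+2$ constituents, whereas (M) predicts two.

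### Previous results

* **Depth zero.** Formula (M) is due to Deligne and to Bonnafé [Bon] for large $q$, and to Bonnafé–Michel [BM] for $q>2$. Cotner [Co] proved it in general, using [GRV].
* **Two tori.** It was proved for generic characters in [Lu, St, CI], and by Chan [Ch] for split-generic characters admitting a Howe factorization. For all $p$, Liu–Nie–Yu [LNY] computed the self-intertwining number for an elliptic torus and a convex Borel subgroup.
* **A torus and a Levi subgroup.** Chan [Ch] proved (M) for generic representations of the Levi subgroup.
* **Two Levi subgroups.** Z. Yu [Yu] treated the case $(L,P)=(M,Q)$, for generic constituents of one Deligne–Lusztig representation and with restrictions on $p$. The general case was left open, even for generic representations.

### Results

Let $H$ be any connected affine algebraic group over $\mathbb F_q$. A *Levi subgroup* of $H$ is the centralizer $L$ of an $F$-stable torus. Choose a cocharacter $\lambda$ with $Z_H(\lambda)=L$, and let $U(\lambda)$ be the subgroup contracted by $\lambda$. Let $\mathcal R_L^H$ be the induction defined by the cohomology of the $H^F\times L^F$-variety

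$$
\{x\in H: x^{-1}F(x)\in U(-\lambda)\,U(\lambda)\}.
$$

**Theorem A.**

1. The functors $\mathcal R$ satisfy (M) for all $H$ and all Levi subgroups $L,M$.
2. They are independent of $\lambda$ and transitive. Both $\mathcal R$ and ${}^*\mathcal R$ commute with inflation from quotients by connected unipotent normal subgroups.
3. If $H$ is reductive, $\mathcal R_L^H$ is classical Lusztig induction.

Call $\mathbf L$ *elliptic* if $Z(\mathbf L)^\circ/Z(\mathbf G)^\circ$ is anisotropic. Call $\mathbf P$ *convex* if for each $j\ge1$ there is a parabolic $\mathbf P_j$ with Levi factor $\mathbf L$ such that
$$\mathbf P\cap F\mathbf P\cap\dots\cap F^j\mathbf P=\mathbf P\cap\mathbf P_j.$$
The convex Borel subgroups of [IN, LNY] have this property.

**Theorem B.** Let $p,q,r$ be arbitrary.

1. Every elliptic $\mathbf L$ is a Levi factor of a convex parabolic. For every such $\mathbf P$ we have $R_{L,P}=\mathcal R_L^{G_r}$.
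2. Let $\mathbf M$ be elliptic and $\mathbf Q$ convex. Assume either that $\mathbf L$ is elliptic and $\mathbf P$ is convex, or that $\mathbf M$ is a torus. Then (M) holds for $R_{L,P}$ and $R_{M,Q}$, using $L\cap{}^xQ$ and $P\cap{}^xM$ on the right.
3. For arbitrary $\mathbf L$ and $\mathbf P$, and every generic representation $\psi$ of $L^F$ (see §6), we have $R_{L,P}\psi=\mathcal R_L^{G_r}\psi$.

In particular, for any two tori and any characters,

$$
\langle\mathcal R_T^{G_r}\theta,\mathcal R_{T'}^{G_r}\theta'\rangle=\#\{x\in T^F\backslash G_r^F:{}^x(T',\theta')=(T,\theta)\}.
$$

By B(2), the same formula holds for $\langle R_{T,B}\theta,R_{T',B'}\theta'\rangle$ when $\mathbf T$ is elliptic, $\mathbf B$ is convex, and the second triple is arbitrary. This proves the Scalar Product Conjecture of [Ch] for such $(\mathbf T,\mathbf B)$ and every $p$. We do not determine $R_{L,P}$ on non-generic representations for non-convex $\mathbf P$.

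The main input is of independent interest. For an $\mathbb F_q$-rational cocharacter $\lambda$, let $e_\lambda\in\mathbb C[H^F]$ be the average over $U(\lambda)^F$. Following Crisp–Meir–Onn [CMO1], put
$$r_\lambda\sigma=e_\lambda e_{-\lambda}\sigma$$
for a representation $\sigma$ of $H^F$. This is a representation of $Z_H(\lambda)^F$. Let $i_\lambda$ be the adjoint functor.

**Theorem C.** Let $H$ be an affine algebraic group over $\mathbb F_q$, possibly disconnected. Let $\lambda,\mu$ be rational cocharacters with centralizers $L,M$, and put $\mathcal S=\{x:\lambda\text{ commutes with }{}^x\mu\}$. For representations $\psi$ of $L^F$ and $\psi'$ of $M^F$,

$$
\langle i_\lambda\psi,i_\mu\psi'\rangle=\sum_{x\in L^F\backslash\mathcal S^F/M^F}\langle r_{{}^x\mu}\psi,\ r_\lambda({}^x\psi')\rangle_{(L\cap{}^xM)^F}.
$$

For general linear groups this is the Hopf axiom. Thus $\bigoplus_nK_0(\mathrm{GL}_n(\mathcal O_k/\mathfrak p^r))$ is a PSH-algebra in the sense of Zelevinsky [Ze]. This was known for a large subalgebra [CMO2].

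### Method

We prove Theorem C by Clifford theory, using Boyarchenko's reduction process [Bo]. Allowing all algebraic groups makes an induction on dimension possible. Theorem C bounds the number of representations that can interact under induction, and Shintani descent transfers this bound to twisted Levi subgroups. For large $q$ we then adapt a classical argument (compare [Bon, BM]): the defect in (M) is supported on unipotent elements modulo the centre, so it is invariant under twisting by characters.

As in [Co], we reach small $q$ by a base change of large prime degree. Using sequences of parabolics makes this step an elementary congruence. In particular we reprove Cotner's theorem without [GRV].

## 2. Preliminaries

Algebraic groups are smooth and affine, and are identified with their $\overline{\mathbb F}_q$-points. "Rational" means defined over $\mathbb F_q$. Representations are complex and finite-dimensional. We freely use Lang's theorem, the rational conjugacy of maximal split tori, and the connectedness of centralizers of tori in connected groups.

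### Cocharacters

Let a cocharacter $\lambda$ of $H$ normalize a closed subgroup $J$. Let $P_J(\lambda)$ consist of the $g\in J$ for which $\lim_{t\to0}\lambda(t)g\lambda(t)^{-1}$ exists, and $U_J(\lambda)$ of those for which the limit is $1$. We omit the subscript when $J=H$. The following facts are standard; see [CGP, §2.1].

* **(D1)** $P_J(\lambda)=Z_J(\lambda)\ltimes U_J(\lambda)$. The group $U_J(\lambda)$ is connected unipotent, and its Lie algebra is the sum of the positive weight spaces.
* **(D2)** Multiplication $U_J(-\lambda)\times Z_J(\lambda)\times U_J(\lambda)\to J$ is an open immersion. It is an isomorphism if $J$ is connected solvable.
* **(D3)** If $A\subset J$ is connected, unipotent, normal and $\lambda$-stable, these groups surject onto the corresponding subgroups of $J/A$ with connected kernels. For rational data they therefore surject on rational points.

For commuting $\lambda,\nu$, write $\lambda*\nu$ for $j\lambda+\nu$ with $j\gg0$. If $L=Z_H(\lambda)$, then $Z_H(\lambda*\nu)=Z_L(\nu)$ and $U(\lambda*\nu)=U_L(\nu)\ltimes U(\lambda)$. Hence, for rational cocharacters,

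$$
e_{\lambda*\nu}=e^L_\nu e_\lambda,\qquad r_{\lambda*\nu}=r^L_\nu\, r_\lambda. \tag{1}
$$

A superscript indicates the ambient group.

**Lemma 1.** Let $A$ be a rational connected unipotent normal subgroup, and let $\lambda,\lambda',\lambda''$ be cocharacters of a split torus. Suppose that every weight on $\operatorname{Lie}(H/A)$ which is positive on $\lambda'$ is positive on $\lambda$ or on $\lambda''$. Then $e_\lambda e_{\lambda'}e_{\lambda''}=e_\lambda e_{\lambda''}$ on every representation on which $U_A(\lambda')^F$ acts trivially.

*Proof.* Put $J=U(\lambda')\cap P(-\lambda)\cap P(-\lambda'')$. Applying (D2) twice shows that $J$ is connected and $U(\lambda')^F\subset U(\lambda)^FJ^FU(\lambda'')^F$. The hypothesis on weights gives $J\subset A$. ∎

### Serre duality

For a connected unipotent group $A$, let $A^*$ be the moduli space of multiplicative local systems on $A$. We use the following results from [Bo, §7 and Appendix A]; see also [BD, §3].

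* **(S1)** $A^*$ is a perfect commutative unipotent group, possibly disconnected, and is functorial in families of homomorphisms. A rational point of $A^*$ gives a linear character of $A^F$, denoted by the same letter. If $A$ is commutative, then $A^*$ is connected of dimension $\dim A$, and $(A^*)^F$ is the character group of $A^F$. If $A$ is normal in a connected unipotent group $A'$, then $0\to(A'/A)^*\to A'^*\to A^*$ is exact.
* **(S2)** Let $A\subset A'\subset N$ be connected unipotent groups with $[N,A']\subset A$, and let $\xi\in A^*$ be $N$-invariant. Pulling back $\xi$ along the maps $a\mapsto[n,a]$ defines a homomorphism $\varphi:N/A\to(A'/A)^*$.
* **(S3)** If $[A',A']\subset A$ and the pullback of $\xi\in A^*$ under the commutator map $A'\times A'\to A$ is trivial, then $\xi$ extends to $A'$.

We also need the following consequence.

* **(S4)** If $\lambda$ fixes $\xi\in A^*$, then $\xi$ is trivial on $U_A(\pm\lambda)$.

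Indeed, conjugation by $\lambda(t)$ on $U_A(\lambda)$ extends to $t=0$ as the trivial homomorphism. Pulling back $\xi$ gives a morphism $\mathbb A^1\to U_A(\lambda)^*$ which is constant on $\mathbb G_m$ and zero at $0$.

## 3. Proof of Theorem C

In this section cocharacters are rational, $H$ may be disconnected, and $N$ is the unipotent radical of $H^\circ$.

A *triple* $(H,A,\xi)$ consists of $H$, a rational connected normal subgroup $A\subset N$, and an $H$-invariant point $\xi\in(A^*)^F$. A representation of a subgroup $J^F$ lies *over $\xi$* if $(A\cap J)^F$ acts by $\xi$. We prove Theorem C for $\psi,\psi'$ over $\xi$, by induction on $\dim H/A$. The theorem is the case $A=1$.

### 3.1. Two reduction lemmas

The first lemma is a form of the compatibility with Clifford theory in [CMO1].

**Lemma 2.** Let $A'$ be a rational connected unipotent normal subgroup of $H$. Let $\eta$ be a linear character of $A'^F$ trivial on $U_{A'}(\pm\lambda)^F$, and let $e'_{\pm\lambda}$ be the average over its stabilizer in $U(\pm\lambda)^F$. Denote by a subscript $\eta$ the isotypic part for $A'^F$, or for $(A'\cap L)^F$. Then for every representation $\sigma$ of $H^F$,
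$$(r_\lambda\sigma)_\eta\cong e'_\lambda e'_{-\lambda}\sigma_\eta$$
as representations of the stabilizer of $\eta$ in $L^F$.

*Proof.* Let $e_\eta\in\mathbb C[A'^F]$ be the idempotent of $\eta$. By (D2) for $A'$, the left side is $e_\lambda e_\eta e_{-\lambda}\sigma$. Since $e_\eta ue_\eta=0$ unless $u$ fixes $\eta$, the element $e_\eta e_{\pm\lambda}e_\eta$ is a positive multiple of $e'_{\pm\lambda}e_\eta$. Consequently $e_\eta e_{-\lambda}\sigma=e'_{-\lambda}\sigma_\eta$, and $e_\lambda$ is injective on $e'_\lambda\sigma_\eta$. Now use $e_\lambda=e_\lambda e'_\lambda$. ∎

Taking $A'=A$ shows that $i_\lambda\psi$ lies over $\xi$ whenever $\psi$ does.

Call a triple *terminal* if $N/A$ is commutative and the map $\varphi:N/A\to(N/A)^*$ of (S2) has finite kernel.

**Lemma 3.** If $(H,A,\xi)$ is not terminal, there is a rational connected normal subgroup $A'$ of $H$ such that $A\subsetneq A'\subset N$, the quotient $A'/A$ is commutative, and $\xi$ extends to $A'$.

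*Proof.* Let $C$ be the identity component of the centre of $N/A$, and let $K$ be the identity component of the kernel of $\varphi:N/A\to C^*$. If $K=1$, then $\dim N/A\le\dim C$, and the triple is terminal.

So $K$ is a nontrivial connected normal subgroup of the nilpotent group $N/A$, and therefore $(K\cap C)^\circ\neq1$. Let $A'$ be the preimage of this group, and apply (S3). ∎

### 3.2. Terminal triples

Assume that $(H,A,\xi)$ is terminal. For $n\in N\cap L$, the point $\varphi(n)$ is trivial on $U_N(\pm\lambda)$ by (S4), because the commutators lie in $U_A(\pm\lambda)$. Also $N\cap L$ is the unipotent radical of $L^\circ$. Hence $(L,A\cap L,\xi)$ is again terminal.

**Lemma 4.** If $y\in H^F$ does not lie in $U(\lambda)^F\mathcal S^FA^FU(\mu)^F$, then $e_\lambda ye_\mu=0$ on representations over $\xi$.

*Proof.* We may move $y$ within $P(\lambda)^FyP(\mu)^F$. Two rational parabolic subgroups of $H^\circ/N$ contain a common maximal split torus, so we may assume that $\lambda$ and ${}^y\mu$ commute modulo $N$. Conjugacy of maximal tori in the preimage of that torus gives $y=nx$ with $n\in N^F$ and $x\in\mathcal S^F$.

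Replacing $\mu$ by ${}^x\mu$, assume $y=n$. By (D2) we may also assume $n\in U(-\lambda)\cap U(-\mu)$. By hypothesis $n\notin A$.

The finite group $\ker\varphi$ is $\lambda$-stable, hence centralized by $\lambda$. So $\varphi(n)\ne0$. By (S4), $\varphi(n)$ is trivial on $P_N(-\lambda)$ and on $P_N(-\mu)$. Hence there is $z\in(N\cap U(\lambda)\cap U(\mu))^F$ with $\xi([z,n])\neq1$. The lemma follows from
$$e_\lambda ne_\mu=e_\lambda znz^{-1}e_\mu=\xi([z,n])\,e_\lambda ne_\mu.\qquad∎$$

The next lemma extends a theorem of Howlett–Lehrer [HL], by a similar argument.

**Lemma 5.** If $\sigma$ lies over $\xi$, then $r_\lambda\sigma=e_\lambda\sigma$.

*Proof.* Let $T$ be a maximal split torus. In this proof, weights are weights of $T$ on $\operatorname{Lie}(H/A)$. By Lemma 1, for $\lambda\in X_*(T)$ the orthogonal projection $e_\lambda$ of $\sigma$ depends only on the signs of the weights on $\lambda$. We claim:

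> If the same weights vanish on $\lambda$ and on $\mu$, then $e_\mu$ is injective on $e_\lambda\sigma$.

For $\mu=-\lambda$ this makes $e_\lambda e_{-\lambda}$ positive definite on $e_\lambda\sigma$, which proves the lemma. Take a counterexample with $\dim H/A$ minimal, and then with $\dim Z_{H/A}(\lambda)$ minimal.

*Step 1.* Let $\mathfrak a\subset X_*(T)\otimes\mathbb R$ be the common kernel of the weights vanishing on $\lambda$. The other weights cut $\mathfrak a$ into chambers. By Lemma 1, $e_\mu e_\lambda$ is the product of the projections along a shortest chain of adjacent chambers. So we may assume that $\lambda$ and $\mu$ lie in adjacent chambers.

Let $\nu$ be a generic cocharacter in their common wall. By (1), $e_\nu\sigma$ is a counterexample for $Z_H(\nu)$. By minimality all weights vanish on $\nu$. Thus $\mathfrak a$ has just two chambers, and we may take $\mu=-\lambda$.

*Step 2.* Let $E\ne0$ be the kernel of $e_{-\lambda}$ on $e_\lambda\sigma$. It is $L^F$-stable. If $\nu\in X_*(T)$ is not in $\mathfrak a$, then $e^L_\nu E=0$. Otherwise, by (1), the pair $\lambda*\nu,\ (-\lambda)*\nu$ would be a smaller counterexample. In particular $e_\nu E=0$ for such $\nu$.

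*Step 3.* We show that $e_\lambda vE=0$ for every $v\in U(-\lambda)^F\smallsetminus A$. By Lemma 4 we may assume
$$v\in U(\lambda)^F\,x\,L^FA^FU(\lambda)^F,\qquad \lambda':={}^{x^{-1}}\lambda\in X_*(T).$$
Then $e_\lambda vE=xe_{\lambda'}E$. This vanishes if $\lambda'\notin\mathfrak a$, and also if $\lambda'$ lies in the chamber of $-\lambda$.

Since $\lambda'$ is conjugate to $\lambda$, some weight is nonzero on it. So the only remaining possibility is that $\lambda'$ lies in the chamber of $\lambda$. Then $x$ normalizes $P(\lambda)^\circ A$, and hence so does $v$. Thus $v\lambda(t)v^{-1}\lambda(t)^{-1}\in P(\lambda)A$ for all $t$. Letting $t\to\infty$ gives $v\in P(\lambda)A\cap U(-\lambda)\subset A$, a contradiction.

For $f\in E$ we now have $0=\sum_{v\in U(-\lambda)^F}e_\lambda vf=|U_A(-\lambda)^F|\,f$. So $E=0$, a contradiction. ∎

We can now prove Theorem C for terminal triples. Put $P=P(\lambda)$ and $Q=P(\mu)$. Extend $\psi$ to $(PA)^F$ by letting $U(\lambda)^F$ act trivially and $A^F$ act by $\xi$, and extend $\psi'$ similarly. By Lemma 5, $i_\lambda\psi$ and $i_\mu\psi'$ are induced from these extensions.

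Apply Mackey's theorem for finite groups. By Lemma 4, only the double cosets $(PA)^Fx(QA)^F$ with $x\in\mathcal S^F$ contribute. To study one of them, replace $\mu$ by ${}^x\mu$, so that $x=1$.

By (D3), $(PA\cap QA)^F=(P\cap Q)^FA^F$. By (D1), $P\cap Q$ is the product of $L\cap M$, $U_L(\mu)$, $U_M(\lambda)$ and $U(\lambda)\cap U(\mu)$. The contribution is therefore
$$\langle e^L_\mu\psi,e^M_\lambda\psi'\rangle_{(L\cap M)^F}=\langle r_\mu\psi,r_\lambda\psi'\rangle_{(L\cap M)^F},$$
by Lemma 5 for $L$ and $M$.

It remains to check that $\mathcal S^F\cap(PA)^F(QA)^F=L^FM^F$. Let $ab\in\mathcal S$ with $a\in(PA)^F$ and $b\in(QA)^F$. The cocharacters $\lambda'={}^{a^{-1}}\lambda$ and $\mu'={}^b\mu$ commute, so both lie in $J=PA\cap QA$. Choose $c\in J^F$ such that ${}^c\lambda',{}^c\mu',\lambda,\mu$ lie in one split torus. This torus injects into $PA/U(\lambda)A$, where $\lambda$ is central. Hence ${}^c\lambda'=\lambda$, and likewise ${}^c\mu'=\mu$. Thus $ab=(ac^{-1})(cb)\in L^FM^F$.

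### 3.3. The inductive step

Suppose the triple is not terminal, and take $A'$ as in Lemma 3. The extensions of $\xi$ to $A'$ form a torsor $Y$ under $(A'/A)^*$, on which $H$ acts. By (S1) and Lang's theorem, $Y^F$ is the set of linear characters of $A'^F$ extending $\xi$. The stabilizer of $\eta\in Y^F$ is a rational subgroup $H_\eta$, and $(H_\eta,A',\eta)$ is a triple with $\dim H_\eta/A'<\dim H/A$.

Every linear character of $(A'\cap L)^F$ extending $\xi$ is the restriction of a unique $\lambda$-fixed $\eta\in Y^F$. Uniqueness follows from (S4) and (D2). For existence, note that $A'/A$ is the direct product of its three factors in (D2). We can therefore translate a point of $Y^F$ to a point $\eta$ which is trivial on $U_{A'}(\pm\lambda)$ and has the prescribed restriction. Then $\lambda(t)\eta-\eta$ vanishes on all three factors, so $\eta$ is fixed. Using the operation $*$, we get the same statement for two commuting cocharacters.

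We may take $\psi,\psi'$ irreducible. Choose a $\lambda$-fixed $\eta$ with $\psi_\eta\ne0$, and a $\mu$-fixed $\eta'$ with $\psi'_{\eta'}\neq0$. By Clifford theory and Lemma 2,

$$
i_\lambda\psi=\operatorname{Ind}_{H_\eta^F}^{H^F}i_\lambda^{H_\eta}\psi_\eta,\qquad
i_\mu\psi'=\operatorname{Ind}_{H_{\eta'}^F}^{H^F}i_\mu^{H_{\eta'}}\psi'_{\eta'}. \tag{2}
$$

Decompose each term on the right of Theorem C under $(A'\cap L\cap{}^xM)^F$, and apply Lemma 2 in $L$ and in ${}^xM$. The right side becomes

$$
\sum_{(x,\zeta)}\big\langle r_{{}^x\mu}(\psi_\zeta),\ r_\lambda\big({}^x(\psi'_{x^{-1}\zeta})\big)\big\rangle_{(L\cap{}^xM\cap H_\zeta)^F}. \tag{3}
$$

The sum is over $L^F\times M^F$-orbits of pairs with $x\in\mathcal S^F$ and $\zeta\in Y^F$ fixed by $\lambda$ and ${}^x\mu$. A nonzero term requires $\zeta\in L^F\eta$ and $x^{-1}\zeta\in M^F\eta'$.

If $\eta'\notin H^F\eta$, both sides of Theorem C vanish. Otherwise, conjugate $(\mu,\psi')$ so that $\eta'=\eta$. By (2), the left side is $\langle i_\lambda\psi_\eta,i_\mu\psi'_\eta\rangle_{H_\eta^F}$. In (3) we may take $\zeta=\eta$ and let $x$ run over
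$$(L\cap H_\eta)^F\backslash(\mathcal S\cap H_\eta)^F/(M\cap H_\eta)^F.$$
The two sides agree by induction. This proves Theorem C. ∎

### 3.4. A uniform bound

For connected $H$ with maximal torus $T$, put $W=N_H(T)/Z_H(T)$ and $w_H=|W|$. Recall that a *Cartan subgroup* is a conjugate of $Z_H(T)$.

**Corollary 6.** Let $H$ be connected with a split maximal torus $T$. Let $\Psi$ be an irreducible representation of $L^F$.

1. At most $w_H^2$ irreducible representations $\Psi'$ of $M^F$ satisfy $\Psi\subset r_\lambda i_\mu\Psi'$.
2. If $M$ is a Cartan subgroup, at most $w_H$ of them satisfy $\Psi\subset e_\lambda i_\mu\Psi'$.

*Proof.* We may assume $\lambda,\mu\in X_*(T)$. By conjugacy of maximal split tori in $L$ and $M$, every double coset in Theorem C meets $N_H(T)^F$. So there are at most $w_H$ double cosets.

(1) Choose a cocharacter $\nu$ of $L$ with $r_\nu\Psi\neq0$ and $L_0=Z_L(\nu)$ of minimal dimension. Let $\Psi_0$ be a constituent of $r_\nu\Psi$. By equation (1), $r_{\nu'}\Psi_0=0$ for every noncentral cocharacter $\nu'$ of $L_0$, and $i_\lambda\Psi\subset i_\kappa\Psi_0$ for $\kappa=\lambda*\nu$.

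By Theorem C, $r_\mu i_\kappa\Psi_0$ is a sum of at most $w_H$ representations $i^M_{{}^x\kappa}({}^x\Psi_0)$. By Theorem C again, each of these has at most $w_H$ constituents. The assertion follows by adjunction.

(2) Let $I=P(\mu)N$, a Borel subgroup. Put $\rho=i^I_\mu\Psi'$ and $j^H_\mu\Psi'=\operatorname{Ind}_{I^F}^{H^F}\rho$. We have $r_\mu\sigma\subset r^I_\mu\sigma\subset e_\mu\sigma$ for every $\sigma$, so
$$i_\mu\Psi'\subset j^H_\mu\Psi'\subset\operatorname{Ind}_{P(\mu)^F}^{H^F}\Psi'.$$

Since $w_I=1$, Theorem C shows that $\rho$ and $\rho'=i_\mu^{I\cap L}\Psi'$ are irreducible and that $r^I_\lambda\rho=\rho'$. Thus $\rho$ embeds in the representation induced from $\rho'$ on $P_I(-\lambda)^F$. By (D2), the $U_I(\lambda)^F$-invariants of the latter are $\rho'$. Hence $e^I_\lambda\rho=\rho'$.

Apply this to the $W$-conjugates of $I$, and use the Bruhat decomposition $H^F=\bigcup_wP(\lambda)^FwI^F$. We obtain

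$$
e_\lambda\, j^H_\mu\Psi'\subset\bigoplus_{w\in W}j^L_{w\mu}({}^w\Psi'). \tag{4}
$$

Suppose $\Psi$ occurs in both $j^L_{\mu_1}\Psi_1$ and $j^L_{\mu_2}\Psi_2$, with $\mu_1,\mu_2\in W\mu$. Then $\Psi_2\subset e^L_{\mu_2}j^L_{\mu_1}\Psi_1$. By (4) for $L$, the representation $\Psi_2$ is $W$-conjugate to $\Psi_1$. So all the $\Psi'$ in question lie in one $W$-orbit. ∎

## 4. Galleries

From now on $H$ is connected. Let $S$ be an $F$-stable torus and $L=Z_H(S)$. A *weight* of $S$ now means a nonzero weight on $\operatorname{Lie}H$. A cocharacter of $S$ is *regular* if no weight vanishes on it. Frobenius acts on $X_*(S)$ as $q\tau$ with $\tau$ of finite order, and $F(U(\lambda))=U(\tau\lambda)$.

A *gallery* is a sequence $\gamma=(\lambda_1,\dots,\lambda_d)$ of regular cocharacters of $S$. We extend it to an infinite sequence by $\lambda_{i+d}=\tau\lambda_i$. As with the classical varieties attached to positive braids, put

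$$
X_\gamma=\Big\{(x,u_1,\dots,u_d)\in H\times\prod_{i=1}^dU(\lambda_i):\ x^{-1}F(x)=u_1\cdots u_d\Big\}.
$$

A pair $(g,l)\in H^F\times L^F$ acts by $x\mapsto gxl^{-1}$ and $u_i\mapsto lu_il^{-1}$. Let $K_\gamma(g,l)$ be its Lefschetz number. It is an integer independent of the coefficient prime [DL, Proposition 3.3]. Define adjoint operators on class functions by

$$
R_\gamma f(g)=\frac1{|L^F|}\sum_{l\in L^F}K_\gamma(g,l)f(l),\qquad
{}^*R_\gamma f(l)=\frac1{|H^F|}\sum_{g\in H^F}K_\gamma(g,l)f(g).
$$

The gallery $(-\lambda,\lambda)$ gives $\mathcal R_L^H$. The one-term gallery $(\tau\lambda)$ gives Lusztig's functor for $P(\lambda)$.

Let $D(\lambda,\lambda')$ be the set of weights with different signs on $\lambda$ and $\lambda'$. Say that $\lambda'$ is *between* $\lambda$ and $\lambda''$ if $D(\lambda,\lambda')\subset D(\lambda,\lambda'')$. A *move* on a sequence of regular cocharacters inserts or deletes a term which is between its two neighbours.

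Call $\gamma$ *winding* if some initial segment of its infinite sequence can be transformed by moves into a sequence containing two consecutive terms $\nu,-\nu$. We call $\nu$ a *witness*. The gallery $(-\lambda,\lambda)$ is winding. A gallery is also a gallery in every $F$-stable connected subgroup containing $S$, and a witness remains a witness there.

For semisimple $t$, write $H_t=Z_H(t)^\circ$. This group contains every unipotent element $v$ commuting with $t$. Indeed, $tv$ lies in a Borel subgroup, and in a connected solvable group the centralizer of a semisimple element is connected.

**Lemma 7.** For Jordan decompositions $su\in H^F$ and $tv\in L^F$,

$$
K^H_\gamma(su,tv)=\frac1{|H_t^F|}\sum_{h\in H^F,\ h^{-1}sh=t}K_\gamma^{H_t}(h^{-1}uh,v).
$$

*Proof.* By [DL, Theorem 3.2], the left side is the Lefschetz number of $(u,v)$ on the fixed locus of $(s,t)$. On this locus $x^{-1}sx=t$, and each $u_i$ lies in $U_{Z_H(t)}(\lambda_i)\subset H_t$. By Lang's theorem in $H_t$, the locus is
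$$\{h\in H^F:h^{-1}sh=t\}\times^{H_t^F}X_\gamma^{H_t}.$$
The formula follows. ∎

For $n\geq1$ with $\tau^n=1$, put
$$K_\gamma^{(n)}(g,l)=\#\{z\in X_\gamma:F^n(z)=(g,l)z\}.$$
Define $R_\gamma^{(n)}$ and ${}^*R^{(n)}_\gamma$ using this kernel.

**Lemma 8.** For each prime $\ell\ne p$ and all sufficiently divisible $n$, we have $K_\gamma^{(n)}\equiv K_\gamma\pmod\ell$.

*Proof.* Frobenius over a field of definition of $X_\gamma$ acts invertibly on the lattices $H^i_c(X_\gamma,\mathbb Z_\ell)/\text{torsion}$. Its sufficiently divisible powers are therefore the identity modulo $\ell$. Apply the Grothendieck trace formula. ∎

We recall Shintani descent [DM]. For $a\in H$, put $g=F^n(a)^{-1}a$ and $g'=aF(a)^{-1}$. Then $g\in H^F$ if and only if $g'\in H^{F^n}$. By Lang's theorem, the correspondence $g\leftrightarrow g'F$ identifies class functions on $H^F$ isometrically with class functions on the coset $H^{F^n}F$ of $H^{F^n}\rtimes\langle F\rangle$. It is functorial in $H$, and is the norm map when $H$ is commutative.

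Extend each $F$-stable irreducible representation $\sigma$ of $H^{F^n}$ to the semidirect product, and set $\operatorname{Sh}\sigma(g)=\operatorname{tr}(g'F\mid\sigma)$. These functions form an orthonormal basis of the class functions on $H^F$. Their values are algebraic integers.

**Lemma 9.** Let $\sigma$ and $\Psi$ be $F$-stable irreducible representations of $H^{F^n}$ and $L^{F^n}$ with $\langle R^{(n)}_\gamma\operatorname{Sh}\Psi,\operatorname{Sh}\sigma\rangle\ne0$. Then $\Psi$ occurs in $e_{\lambda_1}\sigma$. If $\gamma$ is winding with witness $\nu$, then $\Psi$ occurs in $r_\nu\sigma$. All idempotents here are taken over $\mathbb F_{q^n}$.

*Proof.* Choose $a\in H$ relating $g$ to $g'$, and $b\in L$ relating $l$ to $l'$. Substitute $x'=axb^{-1}$ and $u_i'=bu_ib^{-1}$. Then $K^{(n)}_\gamma(g,l)$ counts the $F^n$-fixed solutions of
$$x'^{-1}g'F(x')=u_1'\cdots u_d'\,l'.$$
Put $\Phi=e_{\lambda_1}\cdots e_{\lambda_d}F$. The orthogonality relations on $H^{F^n}F$ give

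$$
K^{(n)}_\gamma(g,l)=q^{n\sum_{i=1}^d\dim U(\lambda_i)}\sum_\sigma\overline{\operatorname{Sh}\sigma(g)}\ \operatorname{tr}(l'\Phi\mid\sigma). \tag{5}
$$

We have $\Phi l'=F(l')\Phi$. Let $E=\Phi^j\sigma$ for $j\gg0$. This is an $L^{F^n}$-submodule, and $l'\Phi$ is nilpotent on $\sigma/E$. On $E$ the operator $\Phi$ is invertible and permutes the isotypic components according to $F$. By Schur's lemma, $l\mapsto\operatorname{tr}(l'\Phi\mid\sigma)$ is a linear combination of the $\operatorname{Sh}\Psi$ for $F$-stable constituents $\Psi$ of $E$.

Clearly $E\subset e_{\lambda_1}\sigma$. If $\gamma$ is winding, Lemma 1 with $A=1$ gives
$$\Phi^j=e_{\lambda_1}\cdots e_{\lambda_{jd}}F^j=c\,e_\nu e_{-\nu}\,c'F^j,$$
where $c$ and $c'$ commute with $L^{F^n}$. Thus $E\subset c(r_\nu\sigma)$. ∎

## 5. The Mackey formula for galleries

Let $\gamma,\delta$ be galleries for tori $S,S'$ with centralizers $L,M$. The set $\mathcal S$ in (M) equals $\{x:S\text{ commutes with }{}^xS'\}$.

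**Theorem 10.** Assume one of the following:

* (a) $\gamma$ and $\delta$ are winding;
* (b) $\delta$ is winding and $M$ is a Cartan subgroup;
* (c) $H$ is reductive.

Then
$$
{}^*R^H_\gamma\circ R^H_\delta=\sum_{x\in L^F\backslash\mathcal S^F/M^F}R^L_{{}^x\delta}\circ{}^*R_\gamma^{{}^xM}\circ\operatorname{ad}x.
$$

*Proof.* The difference of the two sides is the operator
$$\Delta f(l)=\frac1{|M^F|}\sum_{m\in M^F}\Delta(l,m)f(m),$$
whose kernel is $\Delta=\Delta_1-\Delta_2$, with

$$
\begin{aligned}
\Delta_1(l,m)&=\frac1{|H^F|}\sum_{g\in H^F}K^H_\gamma(g,l)\,K^H_\delta(g,m),\\
\Delta_2(l,m)&=\frac1{|L^F||M^F|}\sum_{x\in\mathcal S^F}\ \sum_{c\in(L\cap{}^xM)^F}K^L_{{}^x\delta}(l,c)\,K_\gamma^{{}^xM}({}^xm,c).
\end{aligned} \tag{6}
$$

**Step 1: descent to centralizers.** For Jordan decompositions $su\in L^F$ and $tv\in M^F$, we claim that

$$
\Delta^H_{\gamma,\delta}(su,tv)=\frac1{|H_s^F|}\sum_{h\in H^F,\ {}^ht=s}\Delta^{H_s}_{\gamma,{}^h\delta}(u,{}^hv). \tag{7}
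$$

We check this for $\Delta_1$ and $\Delta_2$ separately. By Lemma 7, a kernel $K$ vanishes when exactly one of its arguments is unipotent. So sums over unipotent elements below may be taken over the whole group.

In $\Delta_1$, apply Lemma 7 to both factors, with summation variables $h_1,h_2$. Put $h=h_1^{-1}h_2$. The sum over $h_1$ cancels $|H^F|^{-1}$ and leaves
$$
\frac1{|H_s^F|^2}\sum_{{}^ht=s}\ \sum_{g\in H_s^F}K^{H_s}_\gamma(g,u)\,K^{H_s}_{{}^h\delta}(g,{}^hv),
$$
as required.

In $\Delta_2$, let $s'$ be the semisimple part of $c$. Lemma 7 introduces sums over $a\in L^F$ with ${}^as'=s$ and over $b\in M^F$ with ${}^{xb}t=s'$. Put $y=axb$. The sums over $a,b$ cancel the factor in front and leave
$$
\frac1{|L_s^F||M_t^F|}\sum_{y\in\mathcal S^F,\ {}^yt=s}\ \sum_{c\in(L\cap{}^yM)_s^F}K^{L_s}_{{}^y\delta}(u,c)\,K_\gamma^{({}^yM)_s}({}^yv,c).
$$
Each such $y$ can be written in $|H_s^F|$ ways as $zh$ with $z\in H_s^F$ and ${}^ht=s$. This proves (7).

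**Step 2: large fields.** Assume that

$$
|\alpha(S'^F)|>w_H^2\dim H\quad\text{for every weight }\alpha\text{ of }S'. \tag{8}
$$

We prove $\Delta=0$ by induction on $\dim H$. The case $M=H$ is trivial, so assume that $S'$ has a weight. The groups $H_s$ contain maximal tori of $H$, so $w_{H_s}\le w_H$. Hence (8), and each of (a), (b), (c), passes to the terms of (7). By induction, $\Delta(l,m)=0$ unless the semisimple part of $m$ is central in $H$.

The determinants of $\operatorname{Ad}(m)$ on the weight spaces of $S'$ define a rational homomorphism $\pi:M\to D=\prod_\alpha\mathbb G_m$, where Frobenius permutes the factors of $D$. It kills unipotent elements and the centre of $H$. Therefore

$$
\Delta\big((\chi\circ\pi)f\big)=\Delta f\quad\text{for every character }\chi\text{ of }D^F. \tag{9}
$$

On $S'$, the $\alpha$-component of $\pi$ is $\alpha^j$ with $1\le j\le\dim H$. So (8) gives $|\pi(S'^F)|>w_H^2$.

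Fix a prime $\ell\nmid p|H^F|$. Choose $n$ so divisible that $S$, $S'$ and a maximal torus of $H$ split over $\mathbb F_{q^n}$, and that Lemma 8 applies to every kernel in (6). Define $\Delta^{(n)}$ by replacing each $K$ in (6) by $K^{(n)}$. Then $\Delta^{(n)}\equiv\Delta\pmod\ell$.

For a winding gallery, choose a witness. For any other gallery, take its first term. Call the resulting cocharacters $\nu$ for $\gamma$ and $\nu'$ for $\delta$. Let $\Psi,\Psi'$ be $F$-stable irreducible representations of $L^{F^n},M^{F^n}$, and suppose that

$$
\langle\Delta^{(n)}\operatorname{Sh}\Psi',\operatorname{Sh}\Psi\rangle\ne0. \tag{10}
$$

Expand both compositions in the Shintani bases and apply Lemma 9. In case (a), a nonzero contribution from $\Delta_1^{(n)}$ gives a common constituent of $i_\nu\Psi$ and $i_{\nu'}\Psi'$. A nonzero contribution from $\Delta_2^{(n)}$ gives a common constituent of $r_{{}^x\nu'}\Psi$ and $r_\nu({}^x\Psi')$ for some $x$. By Theorem C over $\mathbb F_{q^n}$, either possibility implies $\Psi\subset r_\nu i_{\nu'}\Psi'$.

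The same holds in case (c), since $e_\lambda\sigma=r_\lambda\sigma$ for reductive groups by Lemma 5. In case (b), $S$ is central in ${}^xM$ for $x\in\mathcal S$, and the same reasoning gives $\Psi\subset e_\nu i_{\nu'}\Psi'$. In every case Corollary 6 shows that, for fixed $\Psi$, at most $w_H^2$ representations $\Psi'$ satisfy (10).

Now take any $F$-stable irreducible $\Psi,\Psi'$. Put $\Psi'_\chi=\Psi'\otimes(\chi\circ\mathrm{Nm}\circ\pi)$, where $\mathrm{Nm}:D^{F^n}\to D^F$ is the norm. This representation is $F$-stable, and with the evident extension
$$\operatorname{Sh}\Psi'_\chi=(\chi\circ\pi)\operatorname{Sh}\Psi'.$$
The norm $S'^{F^n}\to S'^F$ is onto, so the $\Psi'_\chi$ have more than $w_H^2$ distinct central characters. One of them therefore fails (10). For this $\chi$, equation (9) gives

$$
\langle\Delta\operatorname{Sh}\Psi',\operatorname{Sh}\Psi\rangle=\langle\Delta\operatorname{Sh}\Psi'_\chi,\operatorname{Sh}\Psi\rangle\equiv\langle\Delta^{(n)}\operatorname{Sh}\Psi'_\chi,\operatorname{Sh}\Psi\rangle=0
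$$

modulo $\ell\,\overline{\mathbb Z}[1/|H^F|]$. The Shintani bases are orthonormal and integral, so every $\Delta(l,m)$ is divisible by $\ell$. This holds for almost all $\ell$, and hence $\Delta=0$.

**Step 3: arbitrary fields.** Let $\ell\nmid p|H^F|$ be prime. Then $\gamma^\ell=(\lambda_1,\dots,\lambda_{d\ell})$ is a gallery for $F^\ell$ with the same infinite sequence as $\gamma$. Define $\delta^\ell$ likewise. The hypothesis of the theorem holds for $(\gamma^\ell,\delta^\ell)$.

Condition (8) holds for $F^\ell$ when $\ell$ is large. Indeed, $|S'^{F^\ell}|\ge(q^\ell-1)^{\dim S'}$, so $S'^{F^\ell}$ eventually lies in none of the proper subgroups $\ker\alpha^j$ with $1\le j\le w_H^2\dim H$. By Step 2, the kernel $\Delta_{\gamma^\ell,\delta^\ell}$ formed with $F^\ell$ is zero. It therefore suffices to prove

$$
\Delta_{\gamma^\ell,\delta^\ell}(l,m)\equiv\Delta_{\gamma,\delta}(l,m)\pmod\ell\qquad(l\in L^F,\ m\in M^F). \tag{11}
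$$

The shift
$$
\varsigma(x,u_1,\dots,u_{d\ell})=(xu_1,u_2,\dots,u_{d\ell},F^\ell(u_1))
$$
is an equivariant bijective morphism onto the variety of $(\lambda_2,\dots,\lambda_{d\ell+1})$. It preserves Lefschetz numbers, for example by Lemma 8. The maps $\varsigma^d$ and $F$ have the same source and target. This has two consequences.

First, the summands of (6) for $F^\ell$ are invariant under $g\mapsto F(g)$ and under $(x,c)\mapsto(F(x),F(c))$. To see this, apply $F$ to each variety and undo the resulting shift of its gallery. These permutations have order dividing $\ell$, so modulo $\ell$ only the $F$-fixed indices contribute. Likewise $|H^{F^\ell}|\equiv|H^F|\not\equiv0$, and the same holds for $L$ and $M$.

Second, $\rho=F^{-1}\varsigma^d$ is a permutation of $X_{\gamma^\ell}$. Since $\varsigma^{d\ell}=F^\ell$, we have $\rho^\ell=1$. Its fixed points satisfy $F(x)=xu_1\cdots u_d$ and $u_{i+d}=F(u_i)$, so they form a copy of $X_\gamma$. It commutes with $H^F\times L^F$ and with sufficiently divisible powers of $F$. Counting points and using Lemma 8 gives
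$$K_{\gamma^\ell}(g,l)\equiv K_\gamma(g,l)\pmod\ell\qquad(g\in H^F,\ l\in L^F).$$
The same argument applies to every kernel in (6) with $F$-fixed indices. This proves (11), and the theorem. ∎

## 6. Proofs of Theorems A and B

### Proof of Theorem A

We first show, by induction on $\dim H$, that winding galleries $\gamma,\gamma'$ with the same Levi subgroup $L$ give the same operator. We may assume $L\ne H$. By Theorem 10 and induction, the four operators
$${}^*R_\gamma R_\gamma,\qquad{}^*R_\gamma R_{\gamma'},\qquad{}^*R_{\gamma'}R_\gamma,\qquad{}^*R_{\gamma'}R_{\gamma'}$$
are equal. Thus $\|(R_\gamma-R_{\gamma'})f\|^2=0$ for all $f$. Consequently

$$
R_\gamma=\mathcal R_L^H\quad\text{for every winding gallery }\gamma. \tag{12}
$$

This proves independence of $\lambda$, and Theorem 10(a) now gives A(1). For reductive $H$ the same argument applies to all galleries, by Theorem 10(c). This gives A(3).

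Write $X^H_\lambda$ for the variety defining $\mathcal R^H_L$. If $M=Z_L(\mu)$ is a Levi subgroup of $L$, then
$$U(-\lambda)U(\lambda)\cdot U_L(-\mu)U_L(\mu)=U(-(\lambda*\mu))\,U(\lambda*\mu),$$
with unique factorization. By Lang's theorem in $L$, multiplication $X^H_\lambda\times X^L_\mu\to X^H_{\lambda*\mu}$ is an $L^F$-torsor. Transitivity follows from the Künneth formula.

Finally, let $A$ be a rational connected unipotent normal subgroup, and put $A_L=A\cap L$. The preimage of $X_\lambda^{H/A}$ in $H$ is
$$\{x:x^{-1}F(x)\in U(-\lambda)A_LU(\lambda)\}=X^H_\lambda\times^{A_L^F}A_L.$$
Also $A^F\backslash X^H_\lambda\to X_\lambda^{H/A}$ is a fibration with fibres $U_A(-\lambda)\times U_A(\lambda)$. Connected unipotent groups are affine spaces. So, as virtual representations,
$$H^*_c(X^H_\lambda)^{A_L^F}=H^*_c(X_\lambda^{H/A})=H^*_c(X^H_\lambda)^{A^F}.$$
These equalities give both compatibilities with inflation. ∎

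### Proof of Theorem B(1) and B(2)

Take $H=G_r$, and let $S$ be the maximal torus of the subgroup corresponding to $Z(\mathbf L)^\circ$. The tori $S$ and $Z(\mathbf L)^\circ$ have the same rational cocharacter space. Up to positive scalars, the weights of $S$ belong to the set $\Sigma$ of nonzero restrictions of roots of $\mathbf G$. By the Iwahori decomposition, $Z_H(S)=L$, and $U(\lambda)=V$ when $\lambda$ defines $\mathbf P$. If $\mathbf L$ is a torus, $L$ is a Cartan subgroup.

We take signs with respect to all of $\Sigma$; moves for $\Sigma$ are moves for $H$. Ellipticity says that $\Sigma$ vanishes on the $\tau$-fixed cocharacters. Convexity says that there are regular $\kappa_j$ with

$$
D(\lambda,\kappa_j)=\{\alpha\in\Sigma:\text{the sign of }\alpha\text{ is not constant on }\lambda,\tau\lambda,\dots,\tau^j\lambda\}. \tag{13}
$$

For the convex Borel subgroups of [IN, LNY], the positive roots in the right side are closed under addition by definition. Their complement among the positive roots is always closed under addition. So they form an inversion set, and (13) holds.

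*Existence of convex parabolics.* We use eigenvectors, in the spirit of [HN]. Choose $\nu_1,\dots,\nu_m\in X_*(S)\otimes\mathbb C$ with $\tau\nu_b=e^{i\vartheta_b}\nu_b$ and $0<\vartheta_b\le\pi$, which together with their complex conjugates and the $\tau$-fixed vectors span the space. For $\alpha\in\Sigma$, let $b=b(\alpha)$ be the first index with $\alpha(\nu_b)\ne0$. Rescale the $\nu_b$ so that $\operatorname{Re}(e^{ij\vartheta_b}\alpha(\nu_b))\ne0$ for every $\alpha$ and every integer $j$.

For $\mathbf t\in\mathbb R^m$, consider the signs of the numbers $\operatorname{Re}(e^{it_b}\alpha(\nu_b))$. If none is zero, they are the signs of $\Sigma$ on $\sum_b\varepsilon^b\operatorname{Re}(e^{it_b}\nu_b)$ for small $\varepsilon>0$. Hence they are its signs on some cocharacter $\lambda(\mathbf t)$.

Put $\lambda=\lambda(0)$. Then $\tau^j\lambda$ has the signs of $\lambda(j\vartheta_1,\dots,j\vartheta_m)$. A sinusoid changes sign at intervals of length $\pi$, and $\vartheta_b\le\pi$. So (13) holds with $\kappa_j=\lambda(\mathbf t)$ for $t_b=\min(j\vartheta_b,\pi)$.

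*Convex parabolics give winding galleries.* Take $\kappa_1=\tau\lambda$. We show by induction that moves transform $(\lambda,\tau\lambda,\dots,\tau^j\lambda)$ into a sequence beginning with $\lambda,\kappa_j$.

Applying $\tau$ to the case $j-1$, we reach a sequence beginning with $\lambda,\tau\lambda,\tau\kappa_{j-1}$. By (13),
$$D(\lambda,\kappa_j)=D(\lambda,\tau\lambda)\cup D(\tau\lambda,\tau\kappa_{j-1}).$$
Thus $\tau\lambda$ is between $\lambda$ and $\kappa_j$, and
$$D(\tau\lambda,\kappa_j)=D(\lambda,\kappa_j)\smallsetminus D(\lambda,\tau\lambda)\subset D(\tau\lambda,\tau\kappa_{j-1}).$$
So we may insert $\kappa_j$ after $\tau\lambda$, and then delete $\tau\lambda$.

By ellipticity, each $\alpha\in\Sigma$ vanishes on the sum of the $\tau$-orbit of $\lambda$, so it changes sign along that orbit. We may therefore take $\kappa_j=-\lambda$ for large $j$. Hence the galleries $(\lambda)$ and $(\tau\lambda)$ are winding. Now B(1) follows from (12), and B(2) from Theorem 10(a) and (b). ∎

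### Proof of Theorem B(3)

Let $r$ be a positive integer. Let $\mathfrak g=\mathbf G(\breve k)_{\mathbf x,r}/\mathbf G(\breve k)_{\mathbf x,r+}\subset G_r$. Let $\mathfrak t\subset\mathfrak l\subset\mathfrak g$ be the subspaces corresponding to the maximal torus $\mathbf T\subset\mathbf L$ and to $\mathbf L$. Fix a nontrivial character $\phi$ of $\mathbb F_q$.

A rational $L$-invariant linear form $\xi$ on $\mathfrak l$ is *generic* if it satisfies the usual two conditions:

* **(GE1)** $\xi$ is nonzero on the coroot line in $\mathfrak t$ of every root of $\mathbf G$ outside $\mathbf L$.
* **(GE2)** The stabilizer of $\xi|_{\mathfrak t}$ in the Weyl group of $G_0$ lies in the Weyl group of the image $L_0$ of $L$.

A representation $\psi$ of $L^F$ is *generic* if its restriction to $\mathfrak l^F$ is a sum of characters $\phi\circ\xi$ with $\xi$ generic. We may assume that only one $\xi$ occurs.

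Take $n$ so that $\mathbf T$ splits over the unramified extension of degree $n$. Let $e_\xi$ be the idempotent of the character $\xi_n=\phi\circ\operatorname{Tr}\circ\xi$ of $\mathfrak l^{F^n}$. For regular $\lambda$, put $\epsilon=e_\lambda e_\xi$. We claim that

$$
\epsilon v\epsilon=0\qquad\text{for }1\ne v\in U(-\lambda)^{F^n}. \tag{14}
$$

This is the commutator argument of [Lu]. Extend $\xi$ to $\mathfrak q=\mathfrak g\cap P(\lambda)$ by zero on $\mathfrak g\cap U(\lambda)$. The extension is $P(\lambda)$-invariant and vanishes on all root spaces. Let $a\in[0,r]$ be the depth of $v$.

If $a=0$, the image of $v$ in $G_0$ lies in the $P(\lambda)$-double coset of a Weyl element outside $L_0$. By (GE2), $\xi$ and ${}^v\xi$ differ on $\mathfrak q\cap{}^v\mathfrak q$. This gives (14).

If $a>0$, consider the image of $v$ in the Moy–Prasad quotient of depth $a$. Among its nonzero root components, choose one, with root $-\alpha$, for which $\langle\alpha,\lambda\rangle$ is maximal. Let $z$ be an $F^n$-fixed element of the root group of $\alpha$ of depth at least $r-a$. The commutator $c=z^{-1}v^{-1}zv$ lies in $\mathfrak g$. Its weights have the form $j\alpha-\beta$, with $j\ge1$ and $-\beta$ a root occurring in the image of $v$. Hence $c\in\mathfrak q$.

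As $z$ varies, the $\mathfrak t$-component of $c$ runs through the rational points of the coroot line of $\alpha$. By (GE1) we can arrange $\xi_n(c)\neq1$. Now $\epsilon v\epsilon=\epsilon zv\epsilon=\xi_n(c)\,\epsilon v\epsilon$, which proves (14).

It follows that

$$
e_\lambda e_{-\lambda}e_\lambda e_\xi=q^{-n\dim U(-\lambda)}\,e_\lambda e_\xi. \tag{15}
$$

The function on $L^{F^n}F$ corresponding to $\psi$ under Shintani descent transforms by $\xi_n$ under $\mathfrak l^{F^n}$. Indeed, $\psi$ factors through $\bar L=L/\ker\xi$, in which $\mathfrak l/\ker\xi=\mathbb G_a$ is central, and we apply functoriality to the multiplication homomorphism $\mathbb G_a\times\bar L\to\bar L$.

We may therefore insert $e_\xi$ in the traces in (5) when computing $R^{(n)}_\gamma\psi$. By (15), $R^{(n)}_{(\lambda)}\psi$ and $R^{(n)}_{(\lambda,-\lambda,\lambda)}\psi$ differ by a power of $q^n$. For sufficiently divisible $n$ this power is $1$ modulo $\ell$. Lemma 8 then shows that $R_{(\lambda)}\psi$ and $R_{(\lambda,-\lambda,\lambda)}\psi$ are congruent modulo almost every prime $\ell$, so they are equal. The second gallery is winding, and (12) completes the proof. ∎

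**Example.** Suppose $\mathfrak l^F$ acts on both $\psi$ and $\psi'$ by the same generic character $\phi\circ\xi$. Apply Theorem A(2) to $L\to L/\ker\xi$. Since $\mathfrak l/\ker\xi$ is central, $(\mathfrak l\cap{}^x\mathfrak l)^F$ acts on ${}^*\mathcal R^L_{L\cap{}^xL}\psi$ by $\phi\circ\xi$. Likewise it acts on the restriction ${}^*\mathcal R^{{}^xL}_{L\cap{}^xL}({}^x\psi')$ by $\phi\circ{}^x\xi$. By (GE2), only $x\in L^F$ contributes to (M). Hence
$$\langle R_{L,P}\psi,R_{L,P'}\psi'\rangle=\langle\psi,\psi'\rangle$$
for all $\mathbf P,\mathbf P'$. This is the formula of [Yu], now for every $p$ and without assuming that $\psi,\psi'$ occur in a Deligne–Lusztig representation.
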